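\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{TheoremA}{Theorem~A}
\newtheorem*{TheoremB}{Theorem~B}
\newtheorem*{TheoremC}{Theorem~C}
\newtheorem*{TheoremD}{Theorem~D}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\tH}{\widetilde H}
\newcommand{\tlh}{\widetilde{\mathfrak h}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\rH}{\mathrm H}
\newcommand{\Lnil}{\Lambda_{\mathrm{nil}}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\ov}{\overline}
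\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\title[Strongly tempered models of complex groups]{Multiplicity one and Ext-vanishing for strongly tempered models of complex groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Gan--Gross--Prasad models satisfy multiplicity one, and Prasad predicted that their higher Ext-groups vanish on generic representations. They belong to the much larger class of strongly tempered models of the relative Langlands programme, for which such statements have been obtained one family at a time.

We prove both statements for every strongly tempered model of a complex reductive group, including models that involve a unipotent subgroup or a Weil representation. In fact every standard module has multiplicity at most one and no higher homology. The proof uses no classification. As in the theory of Jordan classes and induced orbits, we move a nilpotent fibre to a semisimple one without changing its dimension. Hermitian duality for holonomic $D$-modules then shows that invariant functionals move with it.
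\end{abstract}

\maketitle

\section{Introduction}

\subsection{Models and their Hamiltonian spaces}\label{ss:models}

All algebraic groups and varieties in this paper are complex. A representation of a reductive group means a Casselman--Wallach representation of the underlying real Lie group.

Let $G$ be connected and reductive, with a maximal torus $T$ of dimension $r$. Following Ben-Zvi--Sakellaridis--Venkatesh \cite{BZSV}, a {\it model} for $G$ consists of an $\mf{sl}_2$-triple $(e,h,f)$ in $\g$, possibly zero, a connected reductive subgroup $H$ centralising the triple, and a symplectic $H$-module $S$. Write $\g=\bigoplus\g_i$ for the grading by $h$, and put
\[U=\exp\g_{\ge1},\qquad \tH=HU,\qquad W=\g_1\oplus S.\]
The form $(f,[x,y])$ makes $\g_1$, and hence $W$, symplectic. The group $H$ maps to $\Sp(W)$, and $x\mapsto(x_1,(f,x))$ maps $\mf u$ to the Heisenberg algebra of $W$. The metaplectic cover splits over the complex group $\Sp(W)$, so the smooth oscillator representation pulls back to $\tH$. Let $\omega$ be this pullback, twisted by an arbitrary continuous character of $H$. For a representation $\pi$ of $G$ we set
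\[m(\pi)=\dim\Hom_{\tH}(\pi\hot\omega,\C),\qquad \rH_i(\pi)=\rH_i(\tH,\pi\hot\omega).\]
Here functionals are continuous, and $\rH_i$ is Schwartz homology \cite{CS}, the Archimedean counterpart of the Ext-groups of the branching problem.

The model has a Hamiltonian $G$-variety
\begin{equation}\label{eq:M}
M=G\times^HE,\qquad E=(\g^e\cap\h^\perp)\oplus S,
\end{equation}
with moment map $\mu\colon M\to\g$. We call the model {\it critical} if the generic stabiliser on $M$ is finite and $\dim M=\dim G+r$. In that case $\mu^{-1}(\zeta)$, for general $\zeta\in\mf t$, is a nonempty finite union of $T$-orbits. Their number $d$ is the {\it degree} of the model. A critical model of degree one is called {\it strongly tempered}.

For $M=T^*X$ this says that $X$ is spherical of rank $r$, with little Weyl group equal to the Weyl group of $G$ \cite{Knop}. It is the geometric form of the requirement in \cite{WZ,MWZ} that the dual group of the model be that of $G$. We impose neither connectedness of the generic stabiliser nor an anomaly condition. Central tori that act trivially on $M$ are harmless for multiplicity one (Remark~\ref{rem:centre}).

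\subsection{The Gan--Gross--Prasad models}\label{ss:GGP}

The basic examples are $\GL_n\subset\GL_{n+1}\times\GL_n$, its orthogonal and symplectic analogues, and their Bessel and Fourier--Jacobi versions. Three properties have been studied intensively for them.

The first is {\it multiplicity one}: $m(\pi)\le1$ for every irreducible $\pi$. Over Archimedean fields this is due to Aizenbud--Gourevitch \cite{AG}, Sun--Zhu \cite{SZ}, Jiang--Sun--Zhu \cite{JSZ1} and Liu--Sun \cite{LS}. The proofs rest on the Gelfand--Kazhdan criterion and on the linear algebra of the classical groups.

The other two were put forward by Prasad \cite{Pr}, primarily over $p$-adic fields. The higher Ext-groups should {\it vanish} on generic, or tempered, representations, and their {\it Euler characteristic} should be given by a simple formula for all representations. For $p$-adic $\GL_{n+1}\times\GL_n$ the vanishing was proved by Chan--Savin \cite{ChS}, and Chan \cite{Chan} extended it, together with multiplicity one, to standard modules. Wu--Zhang \cite{WuZ} proved the Archimedean vanishing for generic representations of $\GL_{n+1}\times\GL_n$, and the formula for the Euler characteristic.

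Wan--Zhang and Mao--Wan--Zhang \cite{WZ,MWZ} exhibited many further strongly tempered models, including one for $E_7$, and proposed that they behave like the Gan--Gross--Prasad models. This leaves the problem of proving the three properties for the whole class. To our knowledge it has been open over every local field. We solve it over $\C$.

\subsection{Main results}

Our approach has a parallel in the treatment of the enhanced and exotic modules by Ambrosio--Carnovale--Esposito--Saunders--Topley \cite{ACEST}. There the invariants come from a Lie algebra, so nilpotency can be tested in that Lie algebra. A nilpotent orbit closure is then studied as the member $z=0$ of a family $\GL_n\cdot(\ov{Lv},z+\mf u_P)$, which sweeps out the closure of a Jordan class. The general member is easy to understand, and the dimension does not jump at $z=0$.

We consider the family $\mu^{-1}(\zeta+\mf n)$, where $B=TN$ is a Borel subgroup and $\zeta\in\mf t$. For a strongly tempered model the general member is one $B$-orbit. The role of the nilpotent member is played by a subscheme $\Lnil$ of $T^*G\times W$, defined in \eqref{eq:Lnil}.

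\begin{TheoremA}
For a critical model the following hold.
\begin{enumerate}
\item $\C[M]^G$ is a finite module over $\C[\g]^G$.
\item $\Lnil$ is a complete intersection of half the dimension of $T^*G\times W$.
\end{enumerate}
\end{TheoremA}

The quantisation of the family is the principal series $I(\chi)$. It is a {\it standard module} when $|\chi|$ is dominant. Every irreducible representation is a quotient of a standard module, and every irreducible tempered or generic representation is itself standard.

\begin{TheoremB}
For a critical model and a standard module $I$ we have $\rH_i(I)=0$ for all $i>0$.
\end{TheoremB}

Theorem~B says that invariant functionals on $I$ deform without obstruction in the direction of a general $\zeta$, where they can be counted. This gives the main result.

\begin{TheoremC}
Let $I$ be a standard module.
\begin{enumerate}
\item For a strongly tempered model, $m(I)\le1$. Hence $m(\pi)\le1$ for every irreducible representation $\pi$.
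\item For a critical model of degree $d$ with $e=0$, we have $m(I)\le d$.
\item For a strongly tempered model with trivial generic stabiliser, $m(I)=1$.
\end{enumerate}
\end{TheoremC}

Write $\mathrm{Wh}(\pi)$ for the space of continuous Whittaker functionals on $\pi$.

\begin{TheoremD}
For a strongly tempered model and any representation $\pi$, all $\rH_i(\pi)$ are finite-dimensional. If the generic stabiliser is trivial then
\[\textstyle\sum_i(-1)^i\dim\rH_i(\pi)=\dim\mathrm{Wh}(\pi).\]
\end{TheoremD}

The argument separates holomorphic from antiholomorphic variables, and we make no claim about other local fields.

\subsection{Related work}

Outside the Gan--Gross--Prasad family, Archimedean multiplicity one was proved for the Ginzburg--Rallis model in \cite{JSZ2}. Van Dijk's conjecture that complex symmetric pairs are Gelfand pairs was recently proved by Li--Xiao--Yu \cite{LXY} and by Ge \cite{Ge}. Those results overlap with Theorem~C in the symmetric pairs of maximal rank. The remaining symmetric pairs are not critical, and most strongly tempered models are not symmetric. For spherical subgroups in general, multiplicities were known to be bounded \cite{KO}. The degree $d$ corresponds to the Weyl group factor in Sakellaridis's formula for generic $p$-adic multiplicities \cite{Sa}.

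Theorem~A is a preliminary step and we claim little novelty for it. Part (1) also follows from Losev's equidimensionality theorem \cite{Lo}. For $e=0$, part (2) is essentially the Lagrangian property of $\mu^{-1}(\mf n)$ predicted by Finkelberg--Ginzburg--Travkin \cite{FGT}. Localisation was applied to higher branching laws for Harish-Chandra modules by W.-W.~Li \cite{Li}. Our analytic input is the Hermitian duality of Kashiwara and Mochizuki, recalled in Section~\ref{ss:hol}. Section~\ref{sec:general} uses the classical methods of Bruhat and Bernstein, in forms close to those of \cite{JSZ2} and \cite{GSS}.

\section{Preliminaries}

\subsection{Notation and conventions}\label{ss:notation}

We identify $\g$ with $\g^*$, and $\mf t$ with $\mf t^*$, by the trace form $(\ ,\ )$ of a faithful representation. Put $L=G^h$ and $P=LU$. Choose $B=TN$ so that $T\subseteq L$ and $N$ contains the opposite $U^-$ of $U$. Then $BP=U^-LU$ is open in $G$. The flag variety is $\cB$. The group
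\[R=B\times\tH\]
acts on $G$ by $(b,a)g=bga^{-1}$. We identify the stabiliser $R_g$ with $\tH\cap g^{-1}Bg$.

For a smooth affine variety $X$, write $\cS(X)$ for the Schwartz space and $\cS^*(X)$ for the tempered generalised functions. The ring $D(X)$ of algebraic differential operators and its complex conjugate $\ov D(X)$ act on $\cS^*(X)$, and the two actions commute.

The complexification of the real Lie algebra of $R$ is $\mf r\oplus\ov{\mf r}$. Let $K_R$ be a maximal compact subgroup, with complexified Lie algebra $\mf k_R$. For a smooth Fr\'echet representation $F$ of moderate growth, $\rH_i(R,F)$ is the homology of the complex
\[\big(\textstyle\bigwedge^\bullet((\mf r\oplus\ov{\mf r})/\mf k_R)\otimes F\big)^{K_R},\]
see \cite{CS}. We write $\rH^i(R,F^*)$ for the cohomology of the continuous dual complex, and $\rH^i_{\rm alg}$ for the cohomology of rational modules. The same notation applies to other groups.

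\subsection{The oscillator representation and the moment map}\label{ss:moment}

The group $\tH$ acts on $W$ by affine symplectic maps, with $U$ acting by translations. The moment map $\mu_W\colon W\to\tlh^*$ is
\[\mu_W(w)(y+x)=\tfrac12\langle yw,w\rangle+\langle x_1,w\rangle+(f,x),\qquad y\in\h,\ x\in\mf u.\]
Let $\nu$ be its quadratic part. We use the following standard facts about $\omega$, whose central character is denoted by $\psi$. Nonzero constants in front of $\nu$ are absorbed by rescaling $W$.
\begin{enumerate}
\item[(O1)] For a Lagrangian $Y\subset W$ and $V=W/Y$, one can realise $\omega$ on $\cS(V)$. Then $\tlh$ acts through the Weyl algebra $D(V)$, and its conjugate acts through $\ov D(V)$. In the Bernstein filtration $\mf u$ acts in degree $\le1$, and $\h$ acts in degree $\le2$ with symbol $\nu$.
\item[(O2)] A subgroup of $\tH$ whose linear part preserves $Y$ acts on $\cS(V)$ by its affine action on $V$, times a multiplier $\psi\circ c$ with $c$ a polynomial cocycle, times a character trivial on unipotent elements.
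\item[(O3)] The Fock module $\mathcal F\subset\omega$ is dense. It has a $K_H$-stable filtration with $\gr\mathcal F=\C[W]$, up to a character of $K_H$. The holomorphic Lie algebra $\h$ raises degrees by at most two, with symbol $\nu$.
\end{enumerate}

The Hamiltonian space is the reduction
\[M=\{(g,\xi,w)\in G\times\g\times W\mid \xi|_{\tlh}=\mu_W(w)\}/\tH,\qquad\mu(g,\xi,w)=\Ad(g)\xi.\]
The description \eqref{eq:M} follows from the isomorphism $U\times(f+\g^e)\simeq f+\g_{\ge-1}$ of \cite[Lemma~2.1]{GG}. The action $s\cdot(g,\xi,w)=(gs^{-h},s^2\Ad(s^h)\xi,sw)$ of $\C^\times$ commutes with $G$ and gives weight two to $\mu$ and to the symplectic form. It grades $\C[M]^G=\C[E]^H$ positively, with $\g^e\cap\g_j$ of weight $j+2$ and $S$ of weight one.

Suppose that the model is critical. The differential $d\mu$ is surjective exactly at the points with finite stabiliser, so $\mu$ is dominant. By generic smoothness, for $\zeta$ in a dense open subset of $\mf t$ the map $\mu$ is smooth along $\mu^{-1}(\zeta)$, and this fibre is a union of $d$ orbits of $T$. We call such $\zeta$ {\it general}, require it to be regular, and shrink the open set when needed.

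The {\it Levi model} is the model for $L$ with zero triple, subgroup $H$ and symplectic module $W$. Its Hamiltonian space is
\[M_L=L\times^HE_L,\qquad E_L=\{(\eta,w)\in\mf l\times W\mid\eta|_{\h}=\nu(w)\}.\]
As $H$-modules $\g^e\simeq\g_0\oplus\g_1$, so $E_L\simeq E$. Hence the Levi model of a critical model is critical. From now on general elements $\zeta$ are taken to be general for both.

\subsection{Examples}

A model is critical exactly when $H$ has finite generic stabiliser on $E$ and $\dim E=\dim H+r$. The map $\C[\g]^G\to\C[E]^H$ is then a graded injection. So a critical model is strongly tempered whenever these two algebras have the same Hilbert series and the general fibre of $E\to E/\!/H$ is one orbit.

\begin{example}
For the three basic Gan--Gross--Prasad models, $E$ is $\mf{gl}_{n+1}$, $\mf{so}_{n+1}$ or $\mf{sp}_{2n}\oplus\C^{2n}$, acted on by $\GL_n$, $\SO_n$ or $\Sp_{2n}$. The criterion holds by classical invariant theory. It also holds for symmetric pairs of maximal rank, by the theorems of Kostant--Rallis.
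\end{example}

\begin{example}
In the six models of \cite{WZ} with $e\ne0$, the group $H$ has type $A_1$ and $E=\mf{sl}_2\oplus\mf{sl}_2\oplus\C^{r-3}$. The table gives half the weights of the summands.
\[
\begin{array}{c|c|c|c}
G&e&\mf{sl}_2\oplus\mf{sl}_2&\C^{r-3}\\ \hline
\SL_6&(3,3)&2,3&2,3\\
\Sp_6\times\SL_2&(3,3)\times0&1,3&2\\
\SO_8\times\SL_2&(4,4)\times0&1,3&2,4\\
\Sp_{10}&(5,5)&3,5&2,4\\
\SO_{12}&(6,6)&3,5&2,4,6\\
E_7&E_6&5,9&2,6,8,12
\end{array}
\]
A general pair of vectors of degrees $a,b$ is determined up to $\SO_3$ by its three inner products, of degrees $2a,a+b,2b$. Together with the last column these are the degrees of $G$. All six models are therefore strongly tempered. The first is the Ginzburg--Rallis model.
\end{example}

\begin{remark}\label{rem:centre}
Models are often written with a central torus $Z\subseteq H$ of $G$ that acts trivially on $M$. Choose a connected subgroup $G_1$ with $G=G_1Z$ and $G_1\cap Z$ finite, and replace $H$ by $(H\cap G_1)^\circ$. If the model for $G/Z$ is strongly tempered, so is the one for $G_1$, because the two Hamiltonian spaces differ by a finite central subgroup. Standard modules restrict to standard modules, so Theorem~C(1) holds for $G$ as well.
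\end{remark}

\subsection{Standard modules}

Write characters of $T$ as $\chi(z)=z^\lambda\ov z^{\lambda'}$, with $\lambda-\lambda'$ integral. Let $I(\chi)$ be the normalised smooth induction from $B$, and put $\lambda_\alpha=\langle\lambda,\alpha^\vee\rangle$. Thus $I(\chi)$ is standard if $\re(\lambda_\alpha+\lambda'_\alpha)\ge0$ for all $\alpha>0$.

\begin{lemma}\label{lem:standard}
Every standard module is isomorphic to some $I(\chi)$ with $\re\lambda$ dominant.
\end{lemma}
\begin{proof}
The parameter of a standard module has the following property: there is no $\alpha>0$ for which $\lambda_\alpha$ and $\lambda'_\alpha$ are both negative integers. Suppose that $\chi$ has this property and that $\re\lambda_\alpha<0$ for a simple root $\alpha$. A principal series of $\SL_2(\C)$ is reducible only if its two parameters are nonzero integers of the same sign. So the principal series of the Levi subgroup attached to $\alpha$ is irreducible, and induction in stages gives $I(\chi)\simeq I(s_\alpha\chi)$. The character $s_\alpha\chi$ has the same property. After finitely many such steps $\re\lambda$ is dominant.
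\end{proof}

\subsection{Holonomic modules and tempered distributions}\label{ss:hol}

Let $\mathcal M$ be a holonomic $\mathcal D$-module on a projective complex manifold, and let $\mf{Db}$ be the sheaf of distributions. We use two theorems.
\begin{enumerate}
\item[(H1)] The sheaves $\mathcal Ext^i_{\mathcal D}(\mathcal M,\mf{Db})$ vanish for $i>0$, and $C(\mathcal M)=\mathcal Hom_{\mathcal D}(\mathcal M,\mf{Db})$ is a holonomic $\ov{\mathcal D}$-module. This is due to Kashiwara \cite{Ka} for regular modules and to Mochizuki \cite{Mo} in general; see also \cite[Chapter~12]{Sab}.
\item[(H2)] $\mathcal M$ has a global good filtration, so it is an increasing union of coherent $\mathcal O$-submodules (Malgrange \cite{Ma}).
\end{enumerate}

\begin{proposition}\label{prop:injective}
If $X$ is smooth and affine and $F$ is a holonomic $D(X)$-module, then $\Ext^i_{D(X)}(F,\cS^*(X))=0$ for $i>0$. The same holds for $\ov D(X)$-modules.
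\end{proposition}
\begin{proof}
Let $j\colon X\to X'$ be a smooth projective compactification with boundary divisor $Z$, and let $\mathcal M=(j_*F)^{\rm an}$. This module is holonomic. Let $\mf{Db}^{\rm mod}$ be the sheaf of distributions with moderate growth along $Z$. It is fine, and its global sections are $\cS^*(X)$. By division of distributions it is the localisation of $\mf{Db}$ at a local equation of $Z$, and equally at the conjugate of that equation. Thus (H1) gives
\[R\mathcal Hom_{\mathcal D}(\mathcal M,\mf{Db}^{\rm mod})=C(\mathcal M)(*\ov Z).\]
Compute the left side with a resolution of $F$ by free $D(X)$-modules of finite rank. This yields a fine resolution of $C(\mathcal M)(*\ov Z)$, whence
\[\Ext^i_{D(X)}(F,\cS^*(X))=\rH^i\big(X',C(\mathcal M)(*\ov Z)\big).\]
Apply (H2) and GAGA on the conjugate variety. The right side becomes a direct limit of cohomology groups of coherent algebraic sheaves on the conjugate of $X$. These vanish for $i>0$ because $X$ is affine. The last assertion follows by complex conjugation.
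\end{proof}

\section{The nilpotent fibre and its semisimple deformation}

For the rest of the paper the model is critical. Since $\dim M=2\dim G+\dim W-2\dim\tH$, this implies
\begin{equation}\label{eq:dimR}
\dim R=\dim G+\tfrac12\dim W.
\end{equation}
We consider the following subschemes of $T^*G\times W=G\times\g\times W$:
\begin{align}
\Lambda_\zeta&=\{(g,\xi,w)\mid \xi|_{\tlh}=\mu_W(w),\ \Ad(g)\xi\in\zeta+\mf n\},\\
\Lnil&=\{(g,\xi,w)\mid \xi|_{\tlh}=\nu(w),\ \Ad(g)\xi\in\mf n\}.\label{eq:Lnil}
\end{align}
Each is defined by $\dim R$ equations. If $\xi$ has degree two and $w$ has degree one, the equations of $\Lnil$ are the leading terms of those of $\Lambda_\zeta$.

\subsection{The nilpotent fibre}

\begin{lemma}\label{lem:nilpotent}
If $\mu(m)$ is nilpotent, then every homogeneous $F\in\C[M]^G$ of positive degree vanishes at $m$. Consequently Theorem~A(1) holds.
\end{lemma}
\begin{proof}
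We may replace $m$ by a point of the closed orbit in $\ov{Gm}$. The Hamiltonian vector field $X_F$ commutes with $G$ and kills the components of $\mu$. Since $\mu$ is dominant and $\dim M/\!/G\le r$, the algebra $\C[M]^G$ is algebraic over $\C[\g]^G$. So $X_F$ kills all invariants.

Let $a\mapsto a^\natural$ be the Reynolds operator. The ideal of the closed orbit $Gm$ consists of those $a$ with $(ab)^\natural(m)=0$ for all $b$. This ideal is preserved by $X_F$, because
\[(X_F(a)b)^\natural=X_F((ab)^\natural)-(aX_F(b))^\natural=-(aX_F(b))^\natural.\]
Hence $X_F(m)=x\cdot m$ for some $x\in\g$, that is, $dF_m=\pm d(x,\mu)_m$. Evaluating on the Euler vector field gives
\[\deg(F)F(m)=\pm2(x,\mu(m)).\]
Now $[x,\mu(m)]=0$ because $X_F$ kills $\mu$, and $\mu(m)\in[\g,\mu(m)]$ because $\mu(m)$ is nilpotent. So the right side is zero. Finiteness follows from the Nullstellensatz and the graded Nakayama lemma.
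\end{proof}

\begin{proposition}\label{prop:isotropic}
\begin{enumerate}
\item $\dim\Lnil=\dim R$, so Theorem~A(2) holds.
\item $R$ has finitely many orbits on $G$.
\item For every $g\in G$, the set $\{w\mid\mu_W(w)|_{\mf r_g}=0\}$ has dimension at most $\frac12\dim W$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The quotient $\Lambda'=B\backslash\Lnil$ consists of the points $(\mf b',\xi,w)\in T^*\cB\times W$ with $\xi\in\mf p$ and $\xi|_\h=\nu(w)$. It lies in the zero fibre of a moment map for $H$. We show that it is isotropic.

For a cocharacter $\gamma$ of $H$, write $\mf l_{>0}$ and $W_{>0}$ for the sums of the positive weight spaces. Then $\mf l_{>0}+\mf u$ is the nilradical of a parabolic subgroup $Q_\gamma$ of $G$. Put
\[Z_\gamma=\{(\mf b',\xi)\in T^*\cB\mid\xi\in\mf l_{>0}+\mf u\}\times W_{>0}.\]
The first factor is the union of the conormal bundles to the finitely many $Q_\gamma$-orbits on $\cB$. The second is an isotropic subspace. So $Z_\gamma$ is isotropic, and so is its subvariety $Z_\gamma\cap\Lambda'$. In the zero fibre of the moment map, the $H$-saturation of an isotropic subvariety is isotropic. Hence $H(Z_\gamma\cap\Lambda')$ is isotropic. Only finitely many sets $Z_\gamma$ occur up to $H$-conjugacy.

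Let $(\mf b',\xi,w)\in\Lambda'$. Then $\xi$ is nilpotent, and so is its component $\xi_{\mf l}$ in $\mf l$. By Lemma~\ref{lem:nilpotent} for the Levi model, $(\xi_{\mf l},w)$ lies in the nullcone of $E_L$. By the Hilbert--Mumford criterion our point lies in some $Z_\gamma$. Thus $\Lambda'$ is isotropic. With \eqref{eq:dimR} this gives $\dim\Lnil\le\dim R$, and the number of equations gives the opposite inequality.

(2) The locus $w=0$ in $\Lambda'$ is the union of the conormal bundles to the $\tH$-orbits on $\cB$. It is isotropic in $T^*\cB$, so its dimension is at most $\dim\cB$. A positive-dimensional family of orbits would make it larger.

(3) The part of $\Lambda'$ over the orbit corresponding to $g$ has dimension $\dim\cB+\dim\{w\mid\nu(w)|_{\mf r_g}=0\}$. So this last set has dimension at most $\frac12\dim W$. It contains the asymptotic cone of the set in (3).
\end{proof}

\subsection{The semisimple fibre}

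\begin{lemma}\label{lem:bigcell}
If the model is strongly tempered, then so is its Levi model, and for general $\zeta$ the variety $\Lambda_\zeta$ is a single $R$-orbit lying over $BP$.
\end{lemma}
\begin{proof}
Since $\zeta+\mf n=\Ad(N)\zeta$, the $R$-orbits on $\Lambda_\zeta$ correspond to the $T$-orbits on $\mu^{-1}(\zeta)$. So there is just one.

The group $U^-\times U$ acts freely on $BP$ with quotient $L$. Over a point of $L$, the equations of $\Lambda_\zeta$ prescribe the components of $\xi$ in $\mf u$ and $\mf u^-$. The remaining equations are those of the analogous variety $\Lambda_{L,\zeta}$ of the Levi model. Hence the $R$-orbits of $\Lambda_\zeta$ over $BP$ correspond to the $(B\cap L)\times H$-orbits on $\Lambda_{L,\zeta}$. The latter variety is nonempty because the Levi model is critical.
\end{proof}

Fix $g\in G$. The group $R_g$ is conjugate to a subgroup of $B$, so it has an eigenvector in every nonzero rational module. By induction on the dimension, its linear action on $W$ preserves a Lagrangian $Y$. It then acts on $V_g=W/Y$ by affine maps.

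For $y\in\mf r_g$, $p\in Y$ and a lift $w$ of $x\in V_g$, we have
\begin{equation}\label{eq:fibre}
\mu_W(w+p)(y)=\mu_W(w)(y)+\langle y\cdot x,p\rangle.
\end{equation}
So the restriction $c_x$ of $\mu_W(w)$ to the stabiliser $\mf r_{g,x}$ depends only on $x$. Up to sign, it is the differential of the homomorphism $R_{g,x}\to\C$ given by the cocycle in (O2). We call $x$ {\it admissible} if $c_x=0$. We regard $\zeta$ as a character of $\mf r$ through the projection to $\mf t$.

\begin{lemma}\label{lem:admissible}
\begin{enumerate}
\item The admissible points of $V_g$ form finitely many $R_g$-orbits.
\item $\Lambda_\zeta$ has a point over $(g,x)$ if and only if $c_x=\zeta|_{\mf r_{g,x}}$. In that case its points over $(g,x)$ form a bundle of affine spaces over an affine space.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:fibre}, the map $w\mapsto\mu_W(w)|_{\mf r_g}$ is affine on the fibre of $W$ over $x$. Its image is the set of all extensions of $c_x$ to $\mf r_g$, and its fibres have dimension equal to the codimension of $R_gx$. A positive-dimensional family of admissible orbits would therefore contradict Proposition~\ref{prop:isotropic}(3). This proves (1).

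For given $g$ and $w$, the equations of $\Lambda_\zeta$ prescribe $\xi$ on $\tlh$ and on $\Ad(g^{-1})\mf b$. They are compatible exactly when $\mu_W(w)$ and $\zeta$ agree on $\mf r_g$. This proves (2).
\end{proof}

\section{Vanishing of higher homology}\label{sec:vanishing}

In this section we prove Theorem~B. Realise $\omega$ on $\cS(V)$ as in (O1), and put $X=G\times V$ and $\cE=\cS(X)=\cS(G)\hot\omega$. The group $\tH$ acts by right translation and by $\omega$. We let $B$ act by twisted left translation, so that on $\cE^*=\cS^*(X)$
\begin{equation}\label{eq:Baction}
(b\cdot u)(g)=(\delta^{1/2}\chi^{-1})(b)\,u(b^{-1}g),\qquad\delta^{1/2}(z)=z^\rho\ov z^\rho.
\end{equation}
By the Iwasawa decomposition and the Poincar\'e lemma for Schwartz functions, the $B$-homology of $\cE$ is $I(\chi)\hot\omega$, concentrated in degree zero, and dually for $\cE^*$. Hence
\begin{equation}\label{eq:shapiro}
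\rH_i(I(\chi))=\rH_i(R,\cE),\qquad \rH^i\big(\tH,(I(\chi)\hot\omega)^*\big)=\rH^i(R,\cE^*).
\end{equation}
We compute the last group in two stages.

\subsection{The antiholomorphic equations}

\begin{lemma}\label{lem:anti}
The modules $D(X)/D(X)\mf r$ and $\ov D(X)/\ov D(X)\ov{\mf r}$ are holonomic, and $\rH^i(\ov{\mf r},\cE^*)=0$ for $i>0$.
\end{lemma}
\begin{proof}
Filter $D(X)=D(G)\otimes D(V)$ by twice the order on $D(G)$ and by the Bernstein filtration on $D(V)$. The associated graded algebra is $\C[T^*G\times W]$. By (O1), a basis of $\mf r$ acts by operators of degree two whose symbols are the equations of $\Lnil$. By Theorem~A(2) these form a regular sequence.

It follows that the Chevalley--Eilenberg complex $D(X)\otimes\bigwedge^\bullet\mf r$ is a free resolution of $D(X)/D(X)\mf r$. The associated graded of this module has support of dimension $\dim X$. That dimension is determined by the grade of the module, so it is the same for the order filtration. Thus the module is holonomic.

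The same argument applies to $\ov{\mf r}$. Therefore
\[\rH^i(\ov{\mf r},\cE^*)=\Ext^i_{\ov D(X)}\big(\ov D(X)/\ov D(X)\ov{\mf r},\cS^*(X)\big),\]
which vanishes for $i>0$ by Proposition~\ref{prop:injective}.
\end{proof}

Let $\cN=(\cE^*)^{\ov{\mf r}}$. It is stable under $R$ and under $D(X)$.

\begin{lemma}\label{lem:rational}
$\cN$ is a rational $R$-module.
\end{lemma}
\begin{proof}
Fix $u\in\cN$. For $\phi\in\cE$, the function $a\mapsto(a\cdot u)(\phi)$ on $R$ is holomorphic, because $\ov{\mf r}$ kills $u$. Since $\cE$ has moderate growth, this function has polynomial growth, with an exponent independent of $\phi$. The holomorphic functions of a given polynomial growth on a smooth affine variety form a finite-dimensional space of regular functions. Hence $a\cdot u=\sum_iF_i(a)u_i$ for finitely many $F_i\in\C[R]$ and $u_i\in\cN$.
\end{proof}

\subsection{The holomorphic equations}

Let $\mathcal U=U(\g)\otimes D(V)\subset D(X)$, where $U(\g)$ acts by left-invariant operators. The action of $\mf u$ on $\cE^*$ is given by a diagonal embedding of $\mf u$ in $\mathcal U$. The next lemma is a variant of the vanishing theorem behind Skryabin's equivalence.

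\begin{lemma}\label{lem:skryabin}
If $\mf u$ acts locally nilpotently on a $\mathcal U$-module $F$, then $\rH^i(\mf u,F)=0$ for $i>0$.
\end{lemma}
\begin{proof}
First take $F=Q:=\mathcal U/\mathcal U\mf u$. The algebra $D(V)$ is the tensor product of the Weyl algebras $\mathcal W(\g_1)$ and $\mathcal W(S)$. The first is the quotient of $U(\mf u)$ in which $\g_{\ge2}$ acts by a nonzero multiple of $(f,-)$. Hence
\[Q\simeq\big(U(\g)\otimes_{U(\g_{\ge2})}\C_f\big)\otimes\mathcal W(S),\]
where $\C_f$ is again given by such a multiple, and $\mf u$ acts by the adjoint action on the first factor. The higher $\mf u$-cohomology of that factor vanishes by \cite[Proposition~5.2]{GG}, applied to the zero isotropic subspace of $\g_1$.

Now use descending induction on $i>0$, for all $F$ at once. If $F$ is generated by $\mf u$-invariants, it is a quotient of a direct sum of copies of $Q$. Then $\rH^i(\mf u,F)$ embeds in $\rH^{i+1}$ of the kernel, which is zero. A general $F$ is the union of the submodules $F_j=\mathcal U\cdot\{v\mid\mf u^jv=0\}$, and each $F_j/F_{j-1}$ is generated by invariants. Cohomology commutes with this union.
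\end{proof}

\begin{theorem}\label{thm:vanishing}
For a standard module $I$ and $i>0$, both $\rH^i(\tH,(I\hot\omega)^*)$ and $\rH_i(I)$ vanish.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:standard} we may take $I=I(\chi)$ with $\re\lambda$ dominant. The Chevalley--Eilenberg complex of $\ov{\mf r}$ is $K_R$-equivariant, so the vanishing in Lemma~\ref{lem:anti} also holds for the $K_R$-finite vectors of $\cE^*$. The Hochschild--Serre spectral sequence for the ideal $\ov{\mf r}$, together with Lemma~\ref{lem:rational}, gives
\[\rH^i(R,\cE^*)=\rH^i(\mf n\oplus\mf u,\cN)^{T\times H}=\rH^i_{\rm alg}(R,\cN).\]

The $\C[G]$-module $\cN$ has a compatible rational action of $B$. It descends to a quasi-coherent sheaf $\cN^\flat$ on $\cB=B\backslash G$. Since $G$ is affine, $\rH^i_{\rm alg}(B,\cN)=\rH^i(\cB,\cN^\flat)$. By \eqref{eq:Baction}, the action of $D(G)$ makes $\cN^\flat$ a module over the twisted differential operators on $\mathcal O(\lambda-\rho)$. Here the convention is that $\mathcal O(\kappa)$ has sections for dominant integral $\kappa$. The Beilinson--Bernstein theorem \cite{BB} says that such modules have no higher cohomology, provided that no $\lambda_\alpha$ with $\alpha>0$ is a negative integer. So $\rH^i_{\rm alg}(B,\cN)=0$ for $i>0$.

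Next, $\cN^B$ is a $\mathcal U$-module on which $U$ acts rationally. By Lemma~\ref{lem:skryabin} it has no higher $U$-cohomology. Finally $H$ is reductive. Hence $\rH^i(R,\cE^*)=0$ for $i>0$.

In particular the image of each differential of the dual complex is a kernel, so it is weakly closed. By the closed range theorem for Fr\'echet spaces, the differentials of the original complex have closed images. So $\rH_i(R,\cE)$ is Hausdorff with dual $\rH^i(R,\cE^*)$. Now use \eqref{eq:shapiro}.
\end{proof}

\section{Deformation of functionals: reductive case}\label{sec:reductive}

\subsection{Infinitesimal deformations}

Fix an algebraic character $\zeta$ of $T$ whose differential is general. Let $A_k=\C[t]/(t^k)$, and let $I_k$ be induced from the $A_k$-valued character $\chi|\zeta|^{2t}$. Put
\[\cH_k=\Hom_{\tH}(I_k\hot\omega,\C).\]
For $n\le k$ we have $I_n=I_k/t^nI_k$, so $\cH_n$ is the kernel of $t^n$ on $\cH_k$. The following lemma holds for every critical model.

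\begin{lemma}\label{lem:deform}
If $I(\chi)$ is standard, then $\dim\cH_k/\cH_n=(k-n)\,m(I(\chi))$ for $k>n\ge0$.
\end{lemma}
\begin{proof}
Each $I_j$ is an iterated extension of copies of $I(\chi)$, and the extensions split as topological vector spaces. By Theorem~\ref{thm:vanishing}, $\rH^1(\tH,(I_j\hot\omega)^*)=0$. So the sequence $0\to I(\chi)\to I_{j+1}\to I_j\to0$ gives $\cH_{j+1}/\cH_j\simeq\cH_1$.
\end{proof}

\subsection{Counting on the semisimple fibre}

\begin{proposition}\label{prop:reductive}
Suppose that $e=0$ and that the model has degree $d$. For every $\chi$ there is a constant $c$ such that $\dim\cH_k\le dk+c$ for all $k$.
\end{proposition}
\begin{proof}
Let $K\supseteq K_H$ be a maximal compact subgroup of $G$. We regard $K$-finite modules as rational $G$-modules. Let $J$ be the $\C[t]$-module of $K$-finite vectors of $I(\chi|\zeta|^{2t})$, in the compact picture. For each $K$-type $\tau$, the module $\Hom_K(\tau,J)$ is free of rank $\dim\tau_\eta$, where $\tau_\eta$ is the weight space for $\eta=\lambda-\lambda'$.

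Choose a finite-dimensional $K$-stable subspace $J_0$ that generates $J/tJ$, and put $J'=U(\g)[t]J_0$. Here $\g$ is the holomorphic Lie algebra, which suffices because $\g\oplus\ov\g=\g\oplus\mf k$. Then $J'+t^kJ=J$ for all $k$. In particular $\Hom_K(\tau,J')$ also has rank $\dim\tau_\eta$. Let $\mathcal C$ be the module of coinvariants of $\h$ and $K_H$ in $J'\otimes\mathcal F$. By density, $\cH_k$ embeds in the dual of $\mathcal C/t^k\mathcal C$. It therefore suffices to show that $\mathcal C$ is a finite $\C[t]$-module of rank at most $d$.

Filter $J'$ by placing $J_0$ in degree zero and giving degree two to $\g$ and to $t$. Then $\mathcal G=\gr J'$ is a finite $G$-equivariant module over $\C[\g][t]$. The centre of $U(\g)$ acts by the infinitesimal character $\lambda+t\zeta$, so
\begin{equation}\label{eq:central}
\big(p(\xi)-p(t\zeta)\big)\mathcal G=0\qquad\text{for all }p\in\C[\g]^G.
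\end{equation}
Modules of covariants are finite over invariants. Hence $\Hom_G(\tau,\mathcal G)$ is finite over $\C[t]$, and it has the same rank $\dim\tau_\eta$ as $\Hom_K(\tau,J')$. Being graded, it has a fibre of that dimension at $t=1$.

By \eqref{eq:central}, $\mathcal G/(t-1)\mathcal G$ is the module of sections of a homogeneous vector bundle $\mathcal L$ on the regular semisimple orbit $G\zeta=G/T$. If $\eta_1,\dots,\eta_s$ are the weights of its fibre, then $\sum_i\dim\tau_{\eta_i}=\dim\tau_\eta$ for all $\tau$. The matrix of dominant weight multiplicities is unitriangular, so $s=1$. Thus $\mathcal L$ is a line bundle.

By (O3), $\gr\mathcal C$ is a quotient of the module $\mathcal C'$ of $H$-semi-invariants, for a fixed character, in
\[\big(\mathcal G\otimes\C[W]\big)\big/\big(\xi|_\h-\nu(w)\big).\]
The displayed module is finite over $\C[E][t]$. So $\mathcal C'$ is finite over $\C[E]^H[t]$, and then over $\C[t]$ by Theorem~A(1) and \eqref{eq:central}. Its fibre at $t=1$ is the space of semi-invariant sections of the pullback of $\mathcal L$ to the scheme $\{(\xi,w)\in E\mid\xi\in G\zeta\}$. As $\zeta$ is general, this scheme is smooth and consists of $d$ orbits of $H$. Each orbit carries at most one such section up to scalars. Hence $\mathcal C'$, and with it $\mathcal C$, is finite of rank at most $d$.
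\end{proof}

For $e=0$, Lemma~\ref{lem:deform} and Proposition~\ref{prop:reductive} give $k\,m(I)\le dk+c$ for all $k$. This proves Theorem~C(2).

\section{Deformation of functionals: general case}\label{sec:general}

We view elements of $\cH_k$ as $R$-invariant tempered generalised functions on $G$ with values in $\omega^*\otimes A_k^*$, as in Section~\ref{sec:vanishing}.

\subsection{Functionals supported on the small cells}

\begin{proposition}\label{prop:small}
For a strongly tempered model there is an integer $n$, independent of $k$, such that $t^nu=0$ for every $u\in\cH_k$ vanishing on $BP$.
\end{proposition}
\begin{proof}
There are finitely many $R$-orbits outside $BP$, and we remove them one at a time. Let $C=Rg$ be such an orbit, closed in an $R$-stable open set $O$, and suppose that $u$ vanishes on $O\setminus C$. Let $n_C$ be the number of admissible orbits in $V_g$, which is finite by Lemma~\ref{lem:admissible}(1). We show that $t^{n_C}u$ vanishes on $O$.

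{\it Restriction to a slice.} Realise $\omega$ on $\cS(V_g)$. Let $\Sigma$ be the germ at $g$ of a complex submanifold complementary to $C$. By invariance, $u$ can be restricted to $\Sigma$, and it vanishes on $O$ if the restriction is zero. The restriction is supported at $g$. In coordinates on $\Sigma$ it is a finite sum $\sum_ju_j$, where $u_j$ collects the derivatives of order $j$ of the delta function. Each $u_j$ is a generalised function on $V_g$ with values in a finite-dimensional representation of $R_g$, on which unipotent elements act unipotently. We need two properties.
\begin{enumerate}
\item[(a)] The union $\operatorname{supp}_g(u)\subseteq V_g$ of the supports of the $u_j$ does not depend on $\Sigma$ or on the coordinates.
\item[(b)] For $y$ in the real Lie algebra of $R_g$, the function $y\cdot u_j$ is a sum of differential operators on $V_g$ applied to the $u_{j'}$ with $j'>j$.
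\end{enumerate}
For (a), any other slice has the form $\{a(\sigma)\sigma\mid\sigma\in\Sigma\}$ for a map $a\colon\Sigma\to R$ with $a(g)=1$. The two restrictions differ by the Taylor expansion at $g$ of the action of $a(\sigma)$. By (O1), the coefficients of this expansion are differential operators on $V_g$. For (b), extend $y$ to a map $\tilde y\colon\Sigma\to\mf r$ whose vector field is tangent to $\Sigma$, and restrict the corresponding invariance equation. The vector field vanishes at $g$, so it does not raise the order. The term $\tilde y-y$ vanishes at $g$, so it lowers the order.

Partition $V_g$ into finitely many smooth $R_g$-stable strata, each of which is either an admissible orbit or contains no admissible point. We may assume that the nilpotent elements of $\mf r_{g,x}$ form a vector bundle over each stratum. Order the strata so that each is open in the complement of the preceding ones. Let $Z$ be a stratum, suppose that $\operatorname{supp}_g(u)$ misses the preceding ones, and let $x\in Z$.

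{\it If $x$ is not admissible, then $x\notin\operatorname{supp}_g(u)$.} Otherwise let $j$ be maximal such that $u_j$ is nonzero near $x$. By (b), $u_j$ is killed near $x$ by the Lie algebra of $R_g$. Since $c_x$ is the differential of an algebraic homomorphism to $\C$, it is nonzero on some nilpotent element. So there is a smooth family of nilpotent elements $y(z)=\sum_i\varphi_i(z)y_i\in\mf r_{g,z}$, for $z\in Z$ near $x$, with $d\psi(c_z(y(z)))\ne0$. Extend the functions $\varphi_i$ off $Z$.

By (O2), the operator $\sum_i\varphi_iy_i$ has order one, and its vector field vanishes on $Z$. It preserves the filtration by transversal order along $Z$. On each graded piece it acts as a bundle endomorphism, equal to $\pm d\psi(c_z(y(z)))$ plus a nilpotent one. It is therefore injective on germs supported on $Z$. As it kills $u_j$, we have a contradiction.

{\it If $x$ is admissible, then $x\notin\operatorname{supp}_g(tu)$.} By Lemma~\ref{lem:bigcell}, $\Lambda_\zeta$ has no point over $g$. By Lemma~\ref{lem:admissible}(2), $\zeta$ is nonzero on $\mf r_{g,x}$. So $\zeta$ is nontrivial on a one-dimensional torus $A\subseteq R_{g,x}$. Using (a), take $\Sigma$ to be cut out by eigenfunctions of $A$. Let $\Sigma'\subseteq V_g$ be an $A$-stable affine subspace through $x$ complementary to the orbit $Z$.

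By (b), microlocal elliptic regularity and descending induction on $j$, the wave front set of each $u_j$ near $x$ is conormal to $Z$. Hence each $u_j$ can be restricted to $\Sigma'$. We obtain a generalised function $u'$ on $\Sigma\times\Sigma'$ with values in $A_k^*$, supported at $(g,x)$ and invariant under $A$.

The cocycle in (O2) vanishes on $A$ at the fixed point $x$. So $A$ acts on scalar generalised functions supported at $(g,x)$ through a real algebraic representation twisted by a character. This action is semisimple. On $A_k^*$ the torus acts through $|\zeta|^{\pm2t}$, which is unipotent. An invariant vector is fixed by the unipotent part, and $\zeta|_A\neq1$, so $tu'=0$.

If $tu$ were nonzero near $x$, its top nonzero component $tu_j$ would be killed by the Lie algebra of $R_g$, by (b), and would restrict to zero on $\Sigma'$. Since $R_g\times\Sigma'\to V_g$ is a submersion near $x$, that component would vanish near $x$. This contradiction proves the claim.

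Passing through the strata in order, we lose one power of $t$ at each admissible orbit and none elsewhere.
\end{proof}

\begin{proof}[Proof of Theorem~C(1)]
Let $I=I(\chi)$ be standard. The group $U^-\times U$ acts freely on $BP=U^-LU$. So the restriction of $u\in\cH_k$ to $BP$ is determined by its restriction to $L$. The latter is an element of the space $\cH_k^L$ attached to the Levi model, once $\chi$ and $\omega$ are twisted by modulus characters.

By Proposition~\ref{prop:small}, the kernel of $\cH_k\to\cH_k^L$ lies in $\cH_n$. The Levi model has degree one by Lemma~\ref{lem:bigcell}. Lemma~\ref{lem:deform} and Proposition~\ref{prop:reductive} now give
\[(k-n)\,m(I)=\dim\cH_k/\cH_n\le\dim\cH_k^L\le k+c\]
for all $k>n$. Hence $m(I)\le1$. An irreducible representation is a quotient of a standard module, so the same bound holds for it.
\end{proof}

\subsection{Existence of functionals}

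We use Bernstein's continuation theorem \cite{Be} in the following form, as in \cite{GSS}. Let $F$ be a regular function on a smooth affine variety $X$, and let $u\ne0$ be a tempered holonomic generalised function on $\{F\ne0\}$. Then $|F|^{2s}u$, defined on $X$ for $\re s\gg0$, continues meromorphically in $s$ with values in $\cS^*(X)$. If $u$ is equivariant for a group under which $F$ is semi-invariant, the leading Laurent coefficient at $s=0$ is nonzero and has the same equivariance as $u$.

\begin{proof}[Proof of Theorem~C(3)]
It remains to show that $m(I)\ge1$. By hypothesis $R$ acts simply transitively on $\Lambda_\zeta$. Let $(g,x)$ lie under a point of $\Lambda_\zeta$. Then $R_{g,x}$ acts simply transitively on the fibre over $(g,x)$, which is contractible by Lemma~\ref{lem:admissible}(2). Hence $R_{g,x}$ is unipotent, and $c_x=\zeta|_{\mf r_{g,x}}=0$.

Let $\kappa$ be any character of $R_g$ that is trivial on unipotent elements. By (O2), the orbit $Z=R_gx$ carries a nonzero measure that is $\kappa$-equivariant for the action of $R_g$ through $\omega$. It is tempered and holonomic away from the boundary of $Z$. Since $R_g$ is trigonalisable, some semi-invariant polynomial vanishes on that boundary but not on $Z$. Continuation gives a nonzero $\kappa$-eigenvector of $R_g$ in $\omega^*$.

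For a suitable $\kappa$, Frobenius reciprocity turns this vector into a nonzero $R$-invariant $\omega^*$-valued measure on $C=Rg$, tempered away from the boundary of $C$. It is holonomic by Lemma~\ref{lem:anti}. The variety $G/\tH$ has an ample linearised line bundle, and some power of it has a $B$-eigensection vanishing on the boundary of $C/\tH$ but not on $C/\tH$. This section is an $R$-semi-invariant function on $G$. A second continuation gives a nonzero element of $\cH_1$.
\end{proof}

\subsection{The Euler characteristic}

\begin{proof}[Proof of Theorem~D]
By Theorems~B and~C, and since $\rH_0(I)$ is Hausdorff by the proof of Theorem~\ref{thm:vanishing}, standard modules have finite-dimensional homology. There are finitely many irreducible representations with a given infinitesimal character. By the Langlands classification they can be ordered so that the kernel of the map from a standard module to its Langlands quotient has only earlier constituents. The functor $-\hot\omega$ is exact on nuclear Fr\'echet spaces. Induction and the long exact sequence show that every representation has finite-dimensional homology. The same ordering shows that the standard modules span the Grothendieck group.

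The Euler characteristic is additive. If the generic stabiliser is trivial, it equals one on every standard module, by Theorems~B and~C(3). The function $\dim\mathrm{Wh}$ is also additive and equals one on every principal series \cite{CHM}. So the two functions agree.
\end{proof}

\end{document}
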